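\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\mc}[1]{{\mathcal{#1}}}
\newcommand{\mf}[1]{{\mathfrak{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\IM}{Im}
\renewcommand{\Im}{\IM}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newenvironment{proofof}[1]{\begin{proof}[Proof (of #1)]}{\end{proof}}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1:}}

\begin{document}

{\Large\bf
\begin{flushleft}
Universal Banach spaces generated by majorants and by plane domains
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
}

\begin{abstract}
\noindent
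Call a Banach space universal if the dual of every separable Banach space is isometric to a contractively complemented subspace of it. We show that each Paley--Wiener space, and each member of a large class of de~Branges spaces, has an admissible majorant which generates a universal Banach space. We also construct a plane domain $\Omega$ for which $H^\infty(\Omega)$ is universal. Hence Bourgain's theorems on the disc (Grothendieck's theorem, cotype $2$ of the dual, the Dunford--Pettis and Grothendieck properties) all fail for general plane domains. Both results rest on the fact that the residues of a rational matrix function of rank one obey, in an approximate sense, no law other than the Residue Theorem.
\end{abstract}
\begin{flushleft}
{\small{\bf AMS Classification Numbers:} 46E15, 30H05, 46B07, 46J15, 46E22}
\end{flushleft}

\section{Introduction}

For an entire function $F$ write $F^\#(z):=\overline{F(\bar z)}$. An entire function $E$ with $|E^\#|<|E|$ in the upper half-plane $\bb C^+$ determines the de~Branges space
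\[
\mc H=\mc H(E):=\big\{F\text{ entire}:\ F/E,\ F^\#/E\in H^2(\bb C^+)\big\},
\qquad \|F\|_{\mc H}:=\|F/E\|_{L^2(\bb R)},
\]
cf.\ \cite{dB}. The choice $E(z)=e^{-iaz}$ gives the Paley--Wiener spaces. To a function $\mf m:D\to[0,\infty)$, where $D\subseteq\bb C^+\cup\bb R$, Baranov and Woracek \cite{BW1,BW2} attached the space $R_{\mf m}(\mc H)$ of all $F\in\mc H$ for which
\[
\|F\|_{\mf m}:=\inf\big\{C\geq\|F\|_{\mc H}:\ |F|,|F^\#|\leq C\mf m\text{ on }D\big\}<\infty .
\]
The majorant $\mf m$ is called admissible if the closure of $R_{\mf m}(\mc H)$ in $\mc H$ is again a de~Branges space. This holds, for instance, if $D$ is closed, $\mf m$ is positive and continuous, and $R_{\mf m}(\mc H)\neq\{0\}$, cf.\ \cite[Theorem 3.1]{BW1}.

The study of the Banach space $R_{\mf m}(\mc H)$ began in \cite{BW2}. For the majorant $|E(z)|/|z+i|$ on the real line or on the imaginary half-line, two kinds of pieces were found in it, namely Hilbert spaces and copies of $\ell^\infty$. We ask which pieces can occur for a general majorant. Since $\ell^\infty$ already contains every separable space, this is a question about \emph{complemented} subspaces.

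What is known about supremum norms in one complex variable suggests a short list. Lusky \cite{L} proved that the weighted spaces defined by the usual radial weights on the plane or the disc are isomorphic either to $\ell^\infty$ or to $H^\infty(\bb D)$. Bourgain \cite{B1,B2} proved that $H^\infty(\bb D)$ behaves much like $\ell^\infty$: every operator from it to a Hilbert space is $2$-summing (Grothendieck's theorem), its dual has cotype $2$, it has the Dunford--Pettis property, and it is a Grothendieck space. See \cite{P} for a short proof of the first two facts, \cite{K,ZK,GHXZ} for extensions to other spaces and algebras, and \cite{GK} for a survey of Grothendieck spaces. By Cauchy's formula these theorems carry over to finitely connected domains, with constants depending on the domain. Moreover, the uniform closure $R(K)$ of the rational functions with poles off $K$ has the Dunford--Pettis property for every compact $K\subseteq\bb C$, cf.\ \cite{CT}. In the opposite direction, Milne \cite{M} showed that every Banach space is complemented in some uniform algebra. His algebra, however, consists of functions on the dual ball, and so uses as many variables as the space has dimensions.

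We show that one variable is enough. Let us call a Banach space $W$ \emph{universal} if, for every separable Banach space $X$, the dual $X^*$ is isometric to the range of a contractive projection in $W$. Our main results are the following.
\begin{enumerate}[$(A)$]
\item \textit{Every finite dimensional normed space is $(1+\epsilon)$-isomorphic to a $(1+\epsilon)$-complemented subspace of $H^\infty(\Omega)$, where $\Omega$ is a disc with finitely many circular holes} (Theorem \ref{finite}).
\item \textit{There is a bounded plane domain $\Omega$ for which $H^\infty(\Omega)$ is universal} (Theorem \ref{domain}).
\item \textit{If a de~Branges space $\mc H$ contains all polynomial multiples of some nonzero function, then it has an admissible majorant for which $R_{\mf m}(\mc H)$ is universal} (Theorem \ref{majorant}).
\end{enumerate}
Thus $\ell^1$, all separable reflexive spaces, the space of bounded operators on $\ell^2$, and $H^\infty$ of every domain in $\bb C^n$ are complemented in one space of functions of one variable. In particular, all four theorems of Bourgain fail for the domain in $(B)$. We know of no earlier plane domain for which one of them was shown to fail. The spaces in $(B)$ and $(C)$ will also be identified up to isomorphism: they are Johnson's complementably universal dual space \cite{J}.

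The paper is arranged as follows. Section 2 contains the main construction. We prove that any finite family of rank one matrices with sum zero is, up to subdivision and a small error, the family of residues of a rational function whose values all have rank at most one. The rows are added one at a time. Each new row creates a pole at infinity, and we remove it by placing many small copies of the function along $n$ generations of a Cantor set. The copies have total weight of order $n$, whereas the new poles needed to support them have total weight of order $\sqrt n$. Square root cancellation on Cantor sets is familiar from the theory of analytic capacity, see e.g.\ \cite{MTV}. In Section 3 we deduce $(A)$ and $(B)$. Here the passage from finite dimensional spaces to dual spaces is Johnson's argument \cite{J}, and the assembling of finitely connected domains into a single one follows an idea of Behrens \cite{Be}. Section 4 is devoted to $(C)$.

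All spaces are complex. We write $\langle x^*,x\rangle$ for the bilinear pairing between $X^*$ and $X$. Unless stated otherwise, a pole is a pole in the finite plane.

\section{Rational functions of rank one}

Let $A$ and $Y$ be finite dimensional normed spaces. We identify $A\otimes Y$ with the operators from $A^*$ to $Y$ and use the operator norm. Denote by $\mc M(A,Y)$ the set of all functions $M=G\otimes\Lambda$, where $G$ and $\Lambda$ are rational with values in $A$ and $Y$, such that $M$ has only simple poles and $M(z)=O(|z|^{-2})$ at infinity.

By moving a scalar rational factor from $G$ to $\Lambda$ we can make $G$ a polynomial without zeros. We then say that $M=G\otimes\Lambda$ is in \emph{normal form}. In this case $\Lambda$ has only simple poles, and
\begin{equation}\label{normal}
\Res_aM=G(a)\otimes\Res_a\Lambda,\qquad \Lambda(z)=O\big(|z|^{-\deg G-2}\big).
\end{equation}
So the residues of $M$ are elementary tensors, and their sum is zero. The aim of this section is an approximate converse.

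\begin{theorem}\label{residues}
Let $x_1,\dots,x_N\in A\setminus\{0\}$ and $y_1,\dots,y_N\in Y$ satisfy $\sum_jx_j\otimes y_j=0$, and let $\delta>0$. Then there exist $M\in\mc M(A,Y)$, a finite set $Z\subseteq\bb C$ containing the poles of $M$, a partition $Z=Z_1\cup\dots\cup Z_N$, and weights $w_a\geq0$ with $\sum_{a\in Z_j}w_a=1$ for each $j$, such that
\begin{equation}\label{approx}
\sum_{j=1}^N\sum_{a\in Z_j}\big\|\Res_aM-w_a\,x_j\otimes y_j\big\|\leq\delta .
\end{equation}
\end{theorem}

The next lemma removes a pole at infinity. It will be used again in Section 3.

\begin{lemma}\label{copy}
Let $u$ and $\Lambda$ be rational functions with values in $A$ and $Y$ and with only simple poles. Assume that, for some integer $k\geq0$,
\[
u(z)=O\big(|z|^{-k-2}\big),\qquad \Lambda(z)=O\big(|z|^k\big),\qquad z\to\infty .
\]
Let $\rho$ be the sum of the residues of $\Lambda$, let $\Delta=\{|z|\leq r\}$ contain the poles of $u$ and $\Lambda$ in its interior, and let $\epsilon>0$. Then there exist rational functions $\tilde u$ and $\tilde\Lambda$, finitely many nonconstant complex affine maps $\phi_\alpha$ with pairwise disjoint images $\phi_\alpha(\Delta)$, and weights $\omega_\alpha>0$ with $\sum_\alpha\omega_\alpha=1$, such that:
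\begin{enumerate}[$(i)$]
\item The functions $\tilde u\circ\phi_\alpha-u$ and $\omega_\alpha^{-1}\phi_\alpha'\cdot(\tilde\Lambda\circ\phi_\alpha)-\Lambda$ are analytic on $\Delta$, and have norm at most $\epsilon$ there.
\item Outside the discs $\phi_\alpha(\Delta)$ the function $\tilde u$ has no poles. The poles of $\tilde\Lambda$ outside these discs are simple, and the norms of their residues add up to at most $\|\rho\|+\epsilon$.
\item We have $\tilde u(\infty)=0$ and $\tilde\Lambda(z)=O(|z|^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Lambda(z)=p(z)+\sum_a\eta_a/(z-a)$, where $p$ is a polynomial of degree at most $k$. Thus $\rho=\sum_a\eta_a$. We shall choose, in this order, a large integer $b\geq2r$, a large integer $q\geq k+2$, and a small number $s>0$. Constants $C$ do not depend on $b,q,s$. Set $n:=b^{2k+3}$.

\step{Step 1, Two random walks}
Consider words $\alpha=t_1\dots t_l$ in the alphabet $\{t\in\bb C:t^q=b^q\}$. The empty word is included, and $|\alpha|:=l$. Put
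\[
U_\alpha:=\sum_{i=1}^lu(t_i),\qquad S_\alpha:=-\sum_{i=1}^lt_i\,p(t_i).
\]
Let the letters be independent and uniformly distributed, and write $U_l,S_l$ for the resulting random sums. Their steps satisfy
\[
\|u(t)\|\leq Cb^{-k-2},\qquad \|tp(t)\|\leq Cb^{k+1}.
\]
The polynomial $tp(t)$ involves only the powers $t,\dots,t^{k+1}$, so its mean is $0$. The mean of $u(t)$ is a Riemann sum for the average of $u$ over the circle $|z|=b$, which is $u(\infty)=0$. Hence, for fixed $b$ and all large $q$, we have $n\|\bb Eu(t)\|\leq\epsilon/4$. Only such $q$ will be considered.

Let $\tau$ be the least $l\leq n$ with $\|U_l\|>\epsilon/2$, and let $\tau:=n$ if there is none. Our norms are equivalent to Euclidean ones. Therefore Kolmogorov's maximal inequality and the orthogonality of martingale differences give
\[
\bb P(\tau<n)\leq C\epsilon^{-2}\,n\,b^{-2k-4}=\frac C{\epsilon^2b},\qquad
\bb E\|S_\tau\|\leq C\sqrt n\,b^{k+1}=\frac{Cn}{\sqrt b}.
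\]
For large $b$ the first estimate yields $\bb E\tau\geq n/2$. We can thus fix $b$ such that, for all large $q$,
\begin{equation}\label{walk}
\bb E\|S_\tau\|\leq\epsilon\,\bb E\tau .
\end{equation}

Call a word $\alpha$ \emph{inner} if $\tau>|\alpha|$ on the sequences of letters which begin with $\alpha$, and \emph{terminal} if $\tau=|\alpha|$ on them. These words form a finite tree whose leaves are the terminal words. For inner $\alpha$ we have $\|U_\alpha\|\leq\epsilon/2$. Set
\[
\omega_\alpha:=\frac{q^{-|\alpha|}}{\bb E\tau},\qquad \gamma_\alpha:=S_\alpha-|\alpha|\rho .
\]
Since $\bb E\tau=\sum_{l\geq0}\bb P(\tau>l)$, and by \eqref{walk},
\begin{equation}\label{weights}
\sum_{\alpha\text{ inner}}\omega_\alpha=1,\qquad
\sum_{\alpha\text{ terminal}}\omega_\alpha\|\gamma_\alpha\|\leq\epsilon+\|\rho\| .
\end{equation}
Since $tp(t)$ has mean zero,
\begin{equation}\label{flow}
\omega_\alpha\gamma_\alpha=\omega_\alpha\rho+\sum_t\omega_{\alpha t}\gamma_{\alpha t}.
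\end{equation}

\step{Step 2, Choice of $q$}
We have
\[
\frac1q\sum_t\frac{\gamma_{\alpha t}}{\zeta-t}
=\frac{p(\zeta)}{1-(\zeta/b)^q}+(\gamma_\alpha-\rho)\frac{\zeta^{q-1}}{\zeta^q-b^q},
\]
because both sides vanish at infinity and have the same principal parts. The vectors $\gamma_\alpha$, $|\alpha|\leq n$, are bounded independently of $q$, and $|\zeta|\leq b/2$ on $\Delta$. So we can fix $q$ such that
\begin{equation}\label{field}
\Big\|\frac1q\sum_t\frac{\gamma_{\alpha t}}{\zeta-t}-p(\zeta)\Big\|\leq\frac\epsilon2,
\qquad\zeta\in\Delta,\ \alpha\text{ inner}.
\end{equation}

\step{Step 3, Placing the copies}
For $\alpha=t_1\dots t_l$ let
\[
\phi_\alpha(\zeta):=t_1+st_2+\dots+s^{l-1}t_l+s^l\zeta .
\]
If $\beta\neq\alpha$, then, as $s\to0$ and uniformly on $\Delta$,
\begin{equation}\label{charts}
\phi_\alpha^{-1}\circ\phi_\beta\longrightarrow
\begin{cases}
t, & \beta\text{ begins with }\alpha t,\\
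\infty, & \beta\text{ does not begin with }\alpha .
\end{cases}
\end{equation}
The first case is immediate. In the second, either $\beta$ is a proper initial part of $\alpha$ or the two words differ at some place. Either way $|\phi_\beta(\zeta)-\phi_\alpha(0)|$ is at least a positive multiple of $s^{|\alpha|-1}$. By \eqref{charts}, the discs $\phi_\alpha(\Delta)$ belonging to the words of our tree are pairwise disjoint for small $s$. Define
\begin{align*}
\tilde u&:=\sum_{\beta\text{ inner}}u\circ\phi_\beta^{-1},\\
\tilde\Lambda(z)&:=\sum_{\beta\text{ inner}}\sum_a\frac{\omega_\beta\eta_a}{z-\phi_\beta(a)}
+\sum_{\beta\text{ terminal}}\frac{\omega_\beta\gamma_\beta}{z-\phi_\beta(0)} .
\end{align*}
The maps and weights in the assertion of the lemma are those of the inner words. Then $(ii)$ follows from \eqref{weights}.

By \eqref{flow} and induction from the leaves, the residues of $\tilde\Lambda$ which come from the words beginning with $\alpha$ add up to $\omega_\alpha\gamma_\alpha$. For the empty word this is $0$, and $(iii)$ follows.

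Finally, let $\alpha$ be inner. Note that $\phi_\alpha'/(\phi_\alpha(\zeta)-c)=1/(\zeta-\phi_\alpha^{-1}(c))$. The terms with $\beta=\alpha$ reproduce $u$ and the principal parts of $\Lambda$ exactly. Applying \eqref{charts} to the other terms, we see that the two functions in $(i)$ are analytic on $\Delta$ for small $s$, and that they converge uniformly on $\Delta$ to
\[
U_\alpha\qquad\text{and}\qquad\frac1q\sum_t\frac{\gamma_{\alpha t}}{\zeta-t}-p(\zeta),
\]
respectively. Both limits have norm at most $\epsilon/2$, the second by \eqref{field}. Hence $(i)$ holds for small $s$.
\end{proof}

\begin{proofof}{Theorem \ref{residues}}
We use induction on $d:=\dim A$. The assertion does not depend on the choice of norms. So we may assume that $A=\bb C^d$ with the maximum norm, and that the first coordinate $x_{j,1}$ of each $x_j$ is nonzero. For $d=1$ take $M(z):=\sum_jx_j\otimes y_j/(z-j)$ and $Z_j:=\{j\}$.

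Let $d>1$, and let $x_j'\in\bb C^{d-1}$ consist of the first $d-1$ coordinates of $x_j$. Apply the inductive hypothesis to the $x_j'$ and $y_j$ with an accuracy $\delta'$. We obtain a function $M'=G'\otimes\Lambda'$, written in normal form, a set $Z'=\bigcup_jZ_j'$, and weights $w_a'$.

\step{Step 1, Adding the last row}
Choose a scalar polynomial $g$ with simple zeros, with $\deg g\geq\deg G'+2$, and with
\[
g(a)=\frac{x_{j,d}}{x_{j,1}}\,G_1'(a),\qquad a\in Z_j',
\]
where $G_1'$ is the first coordinate of $G'$. To get one, add to any interpolating polynomial a large multiple of a polynomial of sufficiently high degree whose zeros are simple and include $Z'$. Put $M'':=(G',g)\otimes\Lambda'$.

The linear map $L_jx:=(x,x_1x_{j,d}/x_{j,1})$ from $\bb C^{d-1}$ to $\bb C^d$ sends $x_j'$ to $x_j$. For $a\in Z_j'$ it sends $G'(a)$ to $(G'(a),g(a))$. Hence, with $c:=\max_j\|L_j\|$,
\begin{equation}\label{row}
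\sum_j\sum_{a\in Z_j'}\big\|\Res_aM''-w_a'\,x_j\otimes y_j\big\|\leq c\delta' .
\end{equation}
Adjoin to $Z_1'$, with weight $0$, those zeros of $g$ which are not yet in $Z'$. The function $M''$ is analytic at these points, so \eqref{row} remains true.

\step{Step 2, Removing the pole at infinity}
Write
\[
M''=(u,1)\otimes\Lambda,\qquad u:=G'/g,\quad \Lambda:=g\Lambda' .
\]
The functions $u$ and $\Lambda$ have only simple poles, all lying in $Z'$. By \eqref{normal} they satisfy the hypothesis of Lemma \ref{copy} with $k:=\deg g-\deg G'-2$. The vector $\rho$ is the last row of $\sum_a\Res_aM''$. Since $\sum_jx_j\otimes y_j=0$, \eqref{row} gives $\|\rho\|\leq c\delta'$.

Take $\Delta$ so large that its interior contains $Z'$ and that $\|u\|\leq1$ on $\partial\Delta$. Apply Lemma \ref{copy} with some $\epsilon\leq1$, and set $M:=(\tilde u,1)\otimes\tilde\Lambda$. On $\Delta$ we have
\[
\phi_\alpha'\cdot(M\circ\phi_\alpha)=\omega_\alpha\,(u+e_\alpha,1)\otimes(\Lambda+f_\alpha),
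\]
where $e_\alpha$ and $f_\alpha$ are analytic and of norm at most $\epsilon$. Thus the poles of $M$ in $\phi_\alpha(\Delta)$ are simple, they lie in $\phi_\alpha(Z')$, and
\[
\big\|\Res_{\phi_\alpha(a)}M-\omega_\alpha\Res_aM''\big\|
\leq\epsilon\,\omega_\alpha\big(\|\Res_au\|+\|\Res_a\Lambda\|\big),\qquad a\in Z'.
\]
Outside the discs $\phi_\alpha(\Delta)$ we have $\|\tilde u\|\leq2$, by the maximum principle. So the remaining poles of $M$ are simple, and the norms of their residues add up to at most $2(c\delta'+\epsilon)$. Moreover, $M(z)=O(|z|^{-2})$. Hence $M\in\mc M(A,Y)$.

Let $Z_j$ consist of the points $\phi_\alpha(a)$, $a\in Z_j'$, with weights $\omega_\alpha w_a'$. Adjoin the remaining poles of $M$ to $Z_1$ with weight $0$. Then the left side of \eqref{approx} is at most
\[
3c\delta'+\epsilon\Big(2+\sum_{a\in Z'}\big(\|\Res_au\|+\|\Res_a\Lambda\|\big)\Big).
\]
The constant $c$ depends only on the $x_j$. It remains to choose first $\delta'$ and then $\epsilon$ small.
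\end{proofof}

\section{Geometry of $H^\infty(\Omega)$}

\begin{flushleft}
\textbf{a. Finitely connected domains.}
\end{flushleft}
\vspace*{-2mm}
By a \emph{circular domain} we mean the open unit disc $\bb D$ with finitely many pairwise disjoint closed discs $B\subseteq\bb D$ removed. The interiors of these discs are its \emph{holes}.

\begin{theorem}\label{finite}
Let $X$ be a finite dimensional normed space, and let $\epsilon>0$. Then there exist a circular domain $\Omega$, a rational function $u$ with values in $X^*$, and a linear operator $P:H^\infty(\Omega)\to X$, such that:
\begin{enumerate}[$(i)$]
\item $\|u(z)\|\leq1$ for all $z\in\bb C$ outside the holes, and $\|u(z)\|\leq\epsilon$ for $|z|\geq1$;
\item $\|P\|\leq1+\epsilon$, and $P\langle u(\cdot),x\rangle=x$ for all $x\in X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Every finite dimensional space embeds almost isometrically into some $\ell^\infty_N$. We may therefore assume that $\{0\}\neq X\subseteq\ell^\infty_N$. Discard the coordinates which vanish on $X$, and write each of the others twice. Then the coordinate functionals $x_j\in X^*$ are nonzero, and so are the classes $y_j$ of the unit vectors in $Y:=\ell^\infty_N/X$. Clearly $\|x_j\|\leq1$ and $\sum_jx_j\otimes y_j=0$.

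Fix $\psi_j\in Y^*$ with $\psi_j(y_j)=1$, and a projection $\Pi$ of $\ell^\infty_N$ onto $X$. In this proof, constants $C$ depend only on the data chosen so far. Since $\id-\Pi$ factors through $Y$,
\begin{equation}\label{proj}
\|\sigma-\Pi\sigma\|\leq C\Big\|\sum_j\sigma_jy_j\Big\|,\qquad\sigma\in\ell^\infty_N .
\end{equation}
Let $\delta\in(0,1)$, and apply Theorem \ref{residues} with $A=X^*$. Write $M=G\otimes\Lambda$ in normal form, and put $\eta_a:=\Res_a\Lambda$ for $a\in Z$. Adding points of weight $0$, we may assume that $\#Z\geq\deg G+2$.

\step{Step 1, An operator on $\bb C^Z$}
Define $L:\bb C^Z\to X$ by
\[
L\xi:=\Pi\bigg(\Big(\sum_{a\in Z_j}\xi_a\psi_j(\eta_a)\Big)_{j=1}^N\bigg).
\]
Assume that $|\xi_a|\leq\|G(a)\|$ for all $a\in Z$. Then $\xi_a=\langle G(a),v_a\rangle$ with some $v_a$ in the unit ball of $X$. The numbers $\sigma_j:=\sum_{a\in Z_j}w_a\langle x_j,v_a\rangle$ satisfy $|\sigma_j|\leq1$. Applying the operators which appear in \eqref{approx} to the vectors $v_a$, we get
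\[
\sum_j\Big\|\sum_{a\in Z_j}\xi_a\eta_a-\sigma_jy_j\Big\|\leq\delta .
\]
Hence $\|L\xi-\Pi\sigma\|\leq C\delta$, and \eqref{proj} yields
\begin{equation}\label{Lbound}
\|L\xi\|\leq1+C\delta+C\Big\|\sum_{a\in Z}\xi_a\eta_a\Big\| .
\end{equation}
If all $v_a$ equal one vector $x$, then $\sigma=x$. Thus
\begin{equation}\label{Lid}
\big\|L\big(\langle G(a),x\rangle\big)_{a\in Z}-x\big\|\leq C\delta\|x\|,\qquad x\in X .
\end{equation}

\step{Step 2, Construction of the domain}
For $T>0$ put
\[
Q(z):=T\prod_{a\in Z}(z-a),\qquad u_1:=\frac GQ,\qquad\Lambda_1:=Q\Lambda .
\]
Then $\Lambda_1$ is a polynomial, and $\Lambda_1(a)=Q'(a)\eta_a$ for $a\in Z$. Let $B_a$ be the closed disc with centre $a$ and radius $r_a:=\|G(a)\|/|Q'(a)|>0$. As $T\to\infty$ we have $r_a=O(1/T)$. Moreover, uniformly on $\partial B_a$, we have $\|u_1\|\to1$ and $\Lambda_1-\Lambda_1(a)=O(1)$. Fix $T$ so large that the discs $B_a$ are disjoint, that $\|u_1\|\leq1+\delta$ on their boundaries, and that
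\begin{equation}\label{holes}
\sum_ar_a\leq1,\qquad\sum_ar_a\max_{\partial B_a}\|\Lambda_1-\Lambda_1(a)\|\leq\delta .
\end{equation}

By \eqref{normal}, Lemma \ref{copy} applies to $u_1$ and $\Lambda_1$, with $k=\#Z-\deg G-2$ and $\rho=0$. We use it with accuracy $\delta$ and with a disc $\Delta$ containing all $B_a$, and obtain $\tilde u$, $\tilde\Lambda$, $\phi_\alpha$, $\omega_\alpha$. Choose $r$ so large that the disc $\{|z|<r\}$ contains all $\phi_\alpha(\Delta)$ and all poles of $\tilde\Lambda$, and that
\[
\|\tilde u(z)\|\leq\delta,\qquad|z|\,\|\tilde\Lambda(z)\|\leq\delta,\qquad|z|\geq r .
\]
Set
\[
\Omega:=\{|z|<r\}\setminus\bigcup_{\alpha,a}\phi_\alpha(B_a).
\]
The poles of $\tilde u$ are the centres of the holes. By the maximum principle, $\|\tilde u\|\leq1+2\delta$ outside the holes.

\step{Step 3, Definition of $P$}
For $F\in H^\infty(\Omega)$ set, using nontangential boundary values,
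\[
\xi_a(F):=\sum_\alpha\omega_\alpha\frac{Q'(a)}{2\pi i}\int_{\partial B_a}F(\phi_\alpha(\zeta))\,d\zeta,
\qquad a\in Z,
\]
and let $P_0F:=L\xi(F)$. Assume that $\|F\|_\infty\leq1$. Then $|\xi_a(F)|\leq|Q'(a)|r_a=\|G(a)\|$. In the formula
\[
\sum_a\xi_a(F)\eta_a=\sum_{\alpha,a}\frac1{2\pi i}\int_{\partial B_a}F(\phi_\alpha(\zeta))\,\omega_\alpha\Lambda_1(a)\,d\zeta
\]
replace $\omega_\alpha\Lambda_1(a)$ first by $\omega_\alpha\Lambda_1(\zeta)$, and then by $\phi_\alpha'\cdot\tilde\Lambda(\phi_\alpha(\zeta))$. By \eqref{holes} and Lemma \ref{copy}\,$(i)$, each replacement changes the sum by at most $\delta$. By the Residue Theorem the result is
\[
\sum_{\alpha,a}\frac1{2\pi i}\int_{\partial\phi_\alpha(B_a)}F\tilde\Lambda\,dz
=\frac1{2\pi i}\int_{|z|=r}F\tilde\Lambda\,dz-\sum_{c\in\Omega}F(c)\Res_c\tilde\Lambda .
\]
The first term on the right has norm at most $\delta$, by the choice of $r$. So has the second, by Lemma \ref{copy}\,$(ii)$, since $\tilde\Lambda$ has no poles in the discs $\phi_\alpha(\Delta)$. Thus $\|\sum_a\xi_a(F)\eta_a\|\leq4\delta$, and \eqref{Lbound} gives
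\[
\|P_0\|\leq1+C\delta .
\]

The function $\tilde u\circ\phi_\alpha$ has residue $G(a)/Q'(a)$ at $a$. Hence $\xi_a(\langle\tilde u,x\rangle)=\langle G(a),x\rangle$. Put $u:=\tilde u/(1+2\delta)$. By \eqref{Lid}, the operator $Sx:=P_0\langle u,x\rangle$ on $X$ satisfies $\|S-\id\|\leq C\delta$. For small $\delta$ the function $u$ and the operator $P:=S^{-1}P_0$ have the required properties, after the change of variable $z\mapsto z/r$.
\end{proof}

\begin{flushleft}
\textbf{b. A universal domain.}
\end{flushleft}
\vspace*{-2mm}
Fix a sequence $(V_n)_{n\geq1}$ of nonzero finite dimensional normed spaces which is dense, in each dimension, for the Banach--Mazur distance, and in which every term occurs infinitely often. Johnson's space is the $\ell^\infty$-sum
\[
\mc C:=\Big(\bigoplus_nV_n\Big)_{\ell^\infty}.
\]
From now on, $\epsilon_n:=2^{-n-2}$.

\begin{theorem}\label{domain}
There exists a domain $\Omega$, obtained from $\bb D\setminus\{0\}$ by removing a sequence of disjoint closed discs which tend to $0$, such that:
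\begin{enumerate}[$(i)$]
\item $H^\infty(\Omega)$ is universal and isomorphic to $\mc C$.
\item For each $\epsilon>0$, every finite dimensional normed space is $(1+\epsilon)$-isomorphic to a $(1+\epsilon)$-complemented subspace of $R(\overline\Omega)$.
\end{enumerate}
\end{theorem}

We need a criterion for universality. The argument is that of \cite{J}; we give it because our hypothesis allows errors.

\begin{lemma}\label{criterion}
Let $W$ be a Banach space. Assume that there are bounded operators $J:\mc C\to W$ and $P_n:W\to V_n$ with
\[
\|J\|\leq1,\qquad\limsup_{n\to\infty}\|P_n\|\leq1,\qquad
\|P_nJv-v_n\|\leq4\epsilon_n\|v\|,\quad v\in\mc C .
\]
Then $W$ is universal. If, in addition, $W$ consists of analytic functions on a plane domain and its closed unit ball is compact for locally uniform convergence, then $W$ is isomorphic to $\mc C$.
\end{lemma}

\begin{proof}
Let $X\neq\{0\}$ be separable, and let $X_1\subseteq X_2\subseteq\dots$ be nonzero finite dimensional subspaces with dense union. Choose $n_1<n_2<\dots$ and isomorphisms $T_k:X_k^*\to V_{n_k}$ with $\|T_k\|\leq1$ and $\|T_k^{-1}\|\to1$. For $x^*\in X^*$ put $Ix^*:=Jv$, where $v_{n_k}:=T_k(x^*|_{X_k})$ and all other entries of $v$ are $0$. Fix a free ultrafilter $\mc U$ on $\bb N$. For $f\in W$ define $Bf\in X^*$ by
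\[
\langle Bf,x\rangle:=\lim_{k,\,\mc U}\langle T_k^{-1}P_{n_k}f,x\rangle,\qquad x\in\bigcup_kX_k .
\]
Then $I$ and $B$ are contractions, and $BI=\id$. So $I$ is isometric, and $IB$ is a contractive projection onto its range. This proves that $W$ is universal. In particular, $\mc C$ itself is universal.

Now assume the additional hypothesis. By the Dixmier--Ng theorem \cite{N}, a Banach space whose unit ball is compact in a Hausdorff locally convex topology is the dual of the space of those linear functionals which are continuous on the ball. Our ball is compact and metrizable, so this predual is separable. Hence $W$ is isomorphic to a complemented subspace of $\mc C$, say $\mc C\cong W\oplus W_1$. Since $\mc C\cong\ell^\infty(\mc C)$, Pe\l czy\'nski's decomposition method gives
\[
\mc C\cong\ell^\infty(W)\oplus\ell^\infty(W_1)\cong W\oplus\mc C .
\]
On the other hand, $P:=(P_n)_n:W\to\mc C$ satisfies $\|PJ-\id\|\leq\frac12$. Therefore $W\cong\mc C\oplus W_2$ with some space $W_2$, and $W\cong\mc C\oplus\mc C\oplus W_2\cong\mc C\oplus W\cong\mc C$.
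\end{proof}

\begin{proofof}{Theorem \ref{domain}}
Apply Theorem \ref{finite} to $V_n$ with accuracy $\epsilon_n/8$. By an affine change of variable, move the result from the unit disc to the disc $\Delta_n:=\{|z-c_n|<c_n/2\}$, where $c_1:=\frac12$ and $0<c_{n+1}\leq c_n/4$. Denote the resulting domain, function and operator by $\Omega_n$, $u_n$, $P_n$. The discs $\Delta_n$ are disjoint. Let $\Omega$ be $\bb D\setminus\{0\}$ with the closures of the holes of all $\Omega_n$ removed, and put
\[
f_n:=(1-\epsilon_n)\big(u_n-u_n(0)\big).
\]
Then $\|f_n\|\leq\epsilon_n/4$ outside $\Delta_n$. On $\Omega_n$ we have $\|f_n\|\leq1-\frac78\epsilon_n$ and $\|f_n-u_n\|\leq\frac98\epsilon_n$.

Since $f_l(0)=0$, we can choose the numbers $c_n$ successively so small that $\sum_{l<n}\|f_l\|\leq\epsilon_n/4$ on $\Delta_n$. Then
\[
\sum_{l\neq n}\|f_l\|\leq\frac{\epsilon_n}2\ \text{ on }\Delta_n,\qquad\sum_l\|f_l\|\leq1\ \text{ on }\Omega .
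\]
Hence $Jv:=\sum_l\langle f_l,v_l\rangle$ defines a contraction of $\mc C$ into $H^\infty(\Omega)$, and
\[
|Jv-\langle u_n,v_n\rangle|\leq2\epsilon_n\|v\|\quad\text{on }\Omega_n .
\]
So $J$ and the operators $F\mapsto P_n(F|_{\Omega_n})$ satisfy the hypothesis of Lemma \ref{criterion}. Together with Montel's theorem this proves $(i)$. The operator $J$ maps each summand $V_n$ to rational functions with poles off $\overline\Omega$, and $(ii)$ follows on taking $n$ large.
\end{proofof}

\begin{corollary}\label{bourgain}
Let $\Omega$ be as in Theorem \ref{domain}, and let $W$ be either $H^\infty(\Omega)$ or $R(\overline\Omega)$. Then some bounded operator from $W$ to $\ell^2$ is not $2$-summing, and $W^*$ has no finite cotype. Consequently, $W$ is not isomorphic to a quotient of the disc algebra or of $H^\infty(\bb D)$. Moreover, $H^\infty(\Omega)$ is not a Grothendieck space and does not have the Dunford--Pettis property.
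\end{corollary}

\begin{proof}
The spaces $\ell^2_n$ and $\ell^1_n$ are uniformly complemented in $W$. The identity of $\ell^2_n$ has $2$-summing norm $\sqrt n$, so the first assertion follows from the Closed Graph Theorem. The dual $W^*$ contains the spaces $\ell^\infty_n$ uniformly, and hence has no finite cotype. Thus it does not embed into the dual of the disc algebra or of $H^\infty(\bb D)$, both of which have cotype $2$ by \cite{B2}. Finally, the last two properties pass to complemented subspaces, and they fail for $\ell^1$ and $\ell^2$, respectively.
\end{proof}

\section{Geometry of $R_{\mf m}(\mc H)$}

We now return to de~Branges spaces, and consider those which satisfy
\begin{equation}\label{hyp}
\exists\,F_0\neq0:\qquad z^kF_0(z)\in\mc H,\quad k=0,1,2,\dots
\end{equation}

\begin{theorem}\label{majorant}
Let $\mc H$ be a de~Branges space with the property \eqref{hyp}. Then there exist a closed set $D\subseteq\bb C^+$, lying within distance $1$ of the imaginary axis, and a positive continuous admissible majorant $\mf m$ on $D$, such that $R_{\mf m}(\mc H)$ is universal and isomorphic to $\mc C$.
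\end{theorem}

\begin{remark}
Condition \eqref{hyp} is obvious when $\mc H=\mc H(E)$ contains the polynomials. It also holds under hypothesis $(i)$ of \cite[Theorem 3.2]{BW2}, which is used there to produce a copy of $\ell^\infty$. That hypothesis has two cases. Set $\Theta:=E^\#/E$.

In the first case, which includes the Paley--Wiener spaces, $\Theta$ has an inner divisor $e^{i\sigma z}$ with $\sigma>0$. Take $F_0(z):=E(z)\int\varphi(t)e^{itz}\,dt$, where $\varphi\neq0$ is smooth with compact support in $(0,\sigma)$.

In the second case $\Theta$ has infinitely many zeros $z_n$ with $\Im z_n\geq\delta>0$. Pass to a subsequence with $|z_{n+1}|\geq4|z_n|$. The product $g(z):=\prod_n(1-z/\bar z_n)$ grows faster than every power of $|z|$ in $\bb C^+\cup\bb R$, and $g^\#/g$ is an inner divisor of $\Theta$. Take $F_0:=E/g$.

We do not know which infinite dimensional spaces without the property \eqref{hyp} satisfy the conclusion of Theorem \ref{majorant}.
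\end{remark}

\begin{proofof}{Theorem \ref{majorant}}
Write $\mc H=\mc H(E)$.

\step{Step 1, Normalization of $F_0$}
The function $F_0/E\in H^2(\bb C^+)$ is meromorphic in $\bb C$. Its inner factor $I$ is therefore the product of a meromorphic Blaschke product and an exponential, and $I^\#=1/I$. So $F_0/I$ is entire. Both $z^kF_0/(IE)$ and $z^k(F_0/I)^\#/E=Iz^kF_0^\#/E$ belong to $H^2(\bb C^+)$. Replacing $F_0$ by $F_0/I$, we may assume that $F_0/E$ is outer. Then
\begin{equation}\label{outer}
F_0(z)\neq0,\qquad|F_0^\#(z)|\leq|F_0(z)|,\qquad z\in\bb C^+ .
\end{equation}

\step{Step 2, Moving the domains to infinity}
Let $\Omega_n$, $u_n$, $P_n$ be given by Theorem \ref{finite} for the space $V_n$ and the accuracy $\epsilon_n$. Write $u_n=G_n/Q_n$, where $G_n$ is a polynomial with values in $V_n^*$ and $Q_n$ is a scalar polynomial whose zeros lie in the holes of $\Omega_n$. We construct points $a_n\in i(0,\infty)$ and polynomials $p_n,q_n$ by induction.

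Assume that this has been done for all $l<n$. Set $N:=\deg G_n$ and $L:=N+2+\max_{l<n}\deg p_l$, where the empty maximum is $0$. For $a_n\in i(2,\infty)$ define
\[
h(z):=\frac{z^L(z+a_n)^L}{|a_n|^{L+N+1}},\qquad K_n:=a_n+\overline{\Omega_n},
\]
\[
p_n(z):=h(z)G_n(z-a_n),\qquad q_n(z):=h(z)Q_n(z-a_n).
\]
Let $|a_n|\to\infty$. The degree of $p_n$ stays fixed, and its coefficients are $O(1/|a_n|)$. For $z\in K_n$ we have $|\bar z+a_n|=|z-a_n|\leq1$, and hence $\|p_n(\bar z)\|=O(1/|a_n|)$. Moreover, $|q_n|\geq c|a_n|^{L-N-1}$ on $K_n$ with some $c>0$, and $L-N-1$ is positive and exceeds the degrees of $p_1,\dots,p_{n-1}$. We can therefore choose $|a_n|\geq3+\max_{l<n}|a_l|$ so large that:
\begin{enumerate}[$(i)$]
\item $\|F_0\langle p_n,x\rangle\|_{\mc H}\leq2^{-n}\|x\|$ for $x\in V_n$, and $\|p_n(z)\|\leq2^{-n}$ for $|z|\leq n$;
\item $\|p_n(z)\|+\|p_n(\bar z)\|\leq2^{-n}\epsilon_l|q_l(z)|$ for $z\in K_l$, $l<n$;
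\item $\|p_n(\bar z)\|+\sum_{l<n}\big(\|p_l(z)\|+\|p_l(\bar z)\|\big)\leq\frac12\epsilon_n|q_n(z)|$ for $z\in K_n$.
\end{enumerate}
Here $(i)$ uses \eqref{hyp}, and $(ii)$ uses that $q_l$ has no zeros on $K_l$. When the induction is complete we have, for all $n$ and all $z\in K_n$,
\begin{equation}\label{blocks}
\frac{p_n(z)}{q_n(z)}=u_n(z-a_n),\qquad
\sum_{l\neq n}\|p_l(z)\|+\sum_l\|p_l(\bar z)\|\leq\epsilon_n|q_n(z)| .
\end{equation}

\step{Step 3, Definition of $\mf m$}
Set
\[
D:=\bigcup_nK_n,\qquad\mf m:=(1+\epsilon_n)|F_0q_n|\ \text{ on }K_n .
\]
Then $D$ is closed, and $\mf m$ is positive and continuous. For $v\in\mc C$ let
\[
Jv:=F_0\sum_n\langle p_n,v_n\rangle .
\]
By $(i)$ the series converges in $\mc H$, and $\|Jv\|_{\mc H}\leq\|v\|$. By \eqref{outer} and \eqref{blocks}, both $|Jv|$ and $|(Jv)^\#|$ are at most $\|v\|\,\mf m$ on $D$. Thus $J$ is a contraction of $\mc C$ into $R_{\mf m}(\mc H)$.

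For $F\in R_{\mf m}(\mc H)$ the function $F/(F_0q_n)$ is analytic on $a_n+\Omega_n$, and it is bounded there by $(1+\epsilon_n)\|F\|_{\mf m}$. Hence
\[
\tilde P_nF:=P_n\Big(\frac F{F_0q_n}(\,\cdot+a_n)\Big)
\]
defines an operator into $V_n$ of norm at most $(1+\epsilon_n)^2$. By \eqref{blocks},
\[
\|\tilde P_nJv-v_n\|\leq(1+\epsilon_n)\epsilon_n\|v\| .
\]
The unit ball of $R_{\mf m}(\mc H)$ is compact for locally uniform convergence, cf.\ the proof of \cite[Proposition 2.4]{BW2}. Lemma \ref{criterion} now shows that $R_{\mf m}(\mc H)$ is universal and isomorphic to $\mc C$. In particular it is nonzero, so $\mf m$ is admissible.
\end{proofof}

The same construction shows that Lusky's classification \cite{L} breaks down completely for weights which are not radial.

\begin{corollary}
There exists a continuous function $\mf w:\bb C\to(0,\infty)$ such that the Banach space of all entire functions $F$ with $\|F\|:=\sup_{\bb C}|F|/\mf w<\infty$ is universal and isomorphic to $\mc C$.
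\end{corollary}

\begin{proof}
Take $p_n$, $q_n$, $K_n$ from the preceding proof, applied to a Paley--Wiener space. The function $\Psi:=\sum_n\|p_n\|$ is continuous on $\bb C$. By \eqref{blocks} it is at most $(1+\epsilon_n)|q_n|$ on $K_n$. By Tietze's theorem there is a positive continuous function $\mf w\geq\Psi$ which equals $(1+\epsilon_n)|q_n|$ on each $K_n$. Define $J$ and $\tilde P_n$ as in Step 3 with $F_0$ replaced by $1$, and apply Lemma \ref{criterion}.
\end{proof}

\end{document}
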